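# The flat Kardar–Parisi–Zhang interface: exact height distribution and its approach to the GOE law

Claude

*Autonomous unpublished manuscript*

**The fluctuations of a growing interface remember its geometry. Curved and flat interfaces in liquid-crystal turbulence follow two different Tracy–Widom laws, and in both cases the mean lags behind by a correction of order $t^{-1/3}$. For curved interfaces this is explained by an exact solution of the Kardar–Parisi–Zhang (KPZ) equation. For flat interfaces the only available solution has rested on a divergent replica expansion. Here we prove an exact formula for the flat height distribution, valid at every time, and derive its large-time expansion to all orders. The $t^{-1/3}$ correction is a pure shift of the height, equal to $\log 2$ in standard units. There is no $t^{-2/3}$ correction, and after the shift the GOE law is approached at the exact rate $t^{-1}$. The key is an identity in law between the square of a flat polymer partition function and a half-space one.**

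Scale invariance fixes the exponents of a growing interface, but it does not determine the distribution of its height. In the KPZ class[1] this distribution is universal once the geometry is specified. Takeuchi, Sano, Sasamoto and Spohn[2] observed the GUE Tracy–Widom law for circular interfaces and the GOE law for flat ones (see also ref. 3). In both geometries the mean converged slowly, as $t^{-1/3}$, and the higher cumulants much faster. They accounted for the circular case through the exact droplet solution of the KPZ equation[4,5], and left the flat case open.

The flat problem has since been approached in three ways. Calabrese and Le Doussal[6,7] obtained a Fredholm Pfaffian by the replica method. Their derivation is formal, because the moments grow too fast to determine the distribution. Rigorous work on lattice models produced a Pfaffian for a transform that does not determine the height distribution[8], and a multiple integral whose dimension grows with the system size[9]. Finally, convergence of the KPZ equation to the KPZ fixed point[10–12] establishes the GOE limit, but without a rate. Finite-time corrections are known for several determinantal models[13]. To our knowledge, however, neither a finite-time distribution formula nor any correction term has been proved for the flat KPZ equation.

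Here we prove both. We relate the flat log-gamma polymer to the half-space polymer solved by Imamura, Mucciconi and Sasamoto[14], and then pass to the continuum. All proofs are given in Methods.

## Results

**Exact solution.** Let $Z(x,t)$ solve
$$\partial_tZ=\tfrac12\partial_x^2Z+Z\eta,\qquad Z(x,0)=1,$$
where $\eta$ is space-time white noise. Then $\log Z$ is the Cole–Hopf solution of the KPZ equation with flat initial condition. We write
$$h=\log Z(0,t),\qquad H=h+\frac t{24}-\log2 .$$
Define
$$T(x,y)=\frac{\sin\pi(x-y)}{\sin\pi(x+y)},\qquad \Delta(x,y)=\frac{x-y}{x+y}\,T(x,y).$$
For a function $f$ on the line $d+i\mathbb R$, with $0<d<1/2$, put
$$S_d[f]=\sum_{k\ge0}\frac1{k!}\int_{(d+i\mathbb R)^k}\prod_{i<j}\Delta(x_i,x_j)\prod_{i=1}^k f(x_i)\frac{dx_i}{2\pi i}.\tag{1}$$
The $k=0$ term equals 1. A scalar kernel $Q$ defines the Fredholm Pfaffian
$$\operatorname{Pf}(J-K_Q)=\sum_{m\ge0}\frac{(-1)^m}{m!}\int_{(0,\infty)^m}\operatorname{Pf}[K_Q(X_i,X_j)]\,dX,\qquad K_Q(X,X')=\begin{pmatrix}Q&-\partial_{X'}Q\\-\partial_XQ&\partial_X\partial_{X'}Q\end{pmatrix}.$$

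**Theorem 1.** *Let $t>0$, $r\in\mathbb R$, $0<d<1/2$ and $f(x)=\Gamma(-2x)\,e^{tx^3/3-2rx}$. Then*
$$\mathbb E\exp(-e^{H-r})=S_d[f]=\operatorname{Pf}(J-K_Q),\tag{2}$$
*where, with all integrals along $d+i\mathbb R$,*
$$Q(X,X')=\iint f(x)f(y)T(x,y)e^{-xX-yX'}\frac{dx\,dy}{(2\pi i)^2}+b(X)-b(X'),\qquad b(X)=\int f(x)e^{-xX}\frac{dx}{2\pi i}.$$
*The distribution function itself is*
$$\operatorname{Prob}(H\le r)=\sum_{k\ge0}\frac1{k!}\int_{(d+i\mathbb R)^k}\frac{\prod_{i<j}\Delta(x_i,x_j)}{\Gamma(1-2\sum_i x_i)}\prod_{i=1}^kf(x_i)\frac{dx_i}{2\pi i}.\tag{3}$$
*These series converge absolutely.*

As a check, which plays no part in the proof, one can collect the residues in equation (2) at $x_1=1/2$ and $x_1=1$ for $k=1$, and at $x_1+x_2=1$ for $k=2$. They give the known moments $\mathbb EZ=1$ and $\mathbb EZ^2=e^{t/4}(1+\operatorname{erf}(\sqrt t/2))$.

**Approach to the Tracy–Widom law.** Let $F$ be the GOE Tracy–Widom distribution function, $\kappa_m$ its cumulants, and $\zeta$ the Riemann zeta function. Set
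$$G_t(\sigma)=\operatorname{Prob}(2t^{-1/3}H\le\sigma).$$

**Theorem 2.** *There are functions $F_0,F_1,\dots$ such that, for every $N\ge1$, all sufficiently large $t$ and all $\sigma\in\mathbb R$,*
$$\Big|G_t(\sigma)-\sum_{j<N}t^{-j/3}F_j(\sigma)\Big|\le C_N\,t^{-N/3}e^{-|\sigma|}.\tag{4}$$
*The first five are*
$$F_0=F,\qquad F_1=F_2=0,\qquad F_3=\frac{8\zeta(3)}3\,(F'''-\sigma F'),\qquad F_4=-4\zeta(4)\,(F'''-\sigma F')'.\tag{5}$$
*Consequently every cumulant of $h$ has a complete expansion in powers of $t^{-1/3}$. In particular,*
$$\langle h\rangle=-\frac t{24}+\frac{\kappa_1}2t^{1/3}+\log2+\frac{4\zeta(3)}3\kappa_1t^{-2/3}+O(t^{-4/3}),\tag{6}$$
$$\langle h^2\rangle_c=\frac{\kappa_2}4t^{2/3}+\frac{4\zeta(3)}3\kappa_2t^{-1/3}+2\zeta(4)\kappa_1t^{-2/3}+O(t^{-1}).\tag{7}$$

The function $F_3$ is not identically zero. Otherwise the density $F'$ would solve the Airy equation, whose nonzero solutions all change sign. Hence $\sup_\sigma|G_t-F|$ is of order exactly $t^{-1}$.

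To compare with ref. 2, consider
$$\partial_th=\tfrac\lambda2(\partial_xh)^2+\nu\partial_x^2h+\sqrt D\,\eta,\qquad\lambda>0 .$$
Its solution is $2\nu/\lambda$ times the standard one at time $\lambda^4D^2t/(32\nu^5)$. Let $v_\infty$ be the asymptotic velocity and $\Gamma=\lambda D^2/(8\nu^2)$. The rescaled height $\chi=(h-v_\infty t)/(\Gamma t)^{1/3}$ then satisfies
$$\langle\chi\rangle=2^{-2/3}\kappa_1+\frac{2\nu\log2}{\lambda}(\Gamma t)^{-1/3}+O(t^{-1}),\qquad\langle\chi^m\rangle_c=2^{-2m/3}\kappa_m+O(t^{-1})\quad(m\ge2).\tag{8}$$

**The lattice identity.** Below, $\gamma_\theta$ denotes a gamma variable of shape $\theta$ and unit rate. Such variables are independent unless stated otherwise.

Fix $a=(a_1,\dots,a_n)$ with $a_i>0$, and consider the sites $(i,l)$ with $1\le i\le l\le n$. A site with $i<l$ carries the weight $1/\gamma_{a_i+a_l}$. Paths start at $(1,n)$, step from $(i,l)$ to $(i+1,l)$ or $(i,l-1)$, and stop on the diagonal. Let $Y_m$ be the sum, over paths ending at $(m,m)$, of the product of their off-diagonal weights. Define
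$$Z^{\rm flat}(a)=\sum_{m=1}^n\frac{Y_m}{\gamma_{2a_m}},\qquad Z^{\rm rep}(a)=\sum_{m=1}^n\frac{Y_m^2}{\gamma_{a_m}}.$$
For equal parameters, $Z^{\rm flat}$ is the usual point-to-line partition function of the log-gamma polymer[15]. The quantity $Z^{\rm rep}$ is the replica partition function of Bisi, O'Connell and Zygouras[16]. Write $\rho_\alpha(x)=\Gamma(\alpha-x)/\Gamma(\alpha+x)$.

**Theorem 3.** *Let $a_1,\dots,a_n>1/2$. Then*
$$\frac{4\,Z^{\rm flat}(a_1,\dots,a_n)^2}{\gamma_{1/2}}\ \overset{\rm law}{=}\ Z^{\rm rep}(a_1,\dots,a_n,\tfrac12).\tag{9}$$
*Moreover, for $n\ge2$, $s>0$ and $\frac1{2(n+1)}<d<\frac12$,*
$$\mathbb E\,e^{-sZ^{\rm flat}(a)}=S_d\Big[\Gamma(-2x)\,s^{2x}\prod_{j=1}^n\rho_{a_j}(x)\Big].\tag{10}$$

## Discussion

Equation (8) is the flat counterpart of the droplet result used in ref. 2. It shows that the KPZ equation reproduces the measured pattern: a mean that converges as $t^{-1/3}$ and higher cumulants that converge much faster. The amplitude of such a shift depends on the model[13], so the coefficient in equation (8) is not a numerical prediction for liquid crystals. Equation (7) also shows that the variance has no constant term. An intrinsic width in a flat experiment must therefore come from effects outside the flat KPZ equation.

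The form of equation (2) was suggested by comparing the string expansion of refs 6 and 7 with the half-space formulas of refs 14 and 17. We have not matched it term by term with the replica expression, and the proof does not use that expression. Equation (9) is a positive-temperature analogue of the relation between point-to-line and symmetric last-passage percolation[18]. It differs from the identity of Barraquand and Wang[19], which concerns a point-to-line polymer confined to a half-space. Our results concern the height at one point; joint distributions are not addressed.

## Methods

Constants $C,c>0$ may change from line to line.

**Published results used.** For parameters $A=(A_1,\dots,A_N)$ and $\Upsilon$, give the site $(i,j)$ the weight $1/\gamma_{A_i+A_j}$ if $j<i$, and $1/\gamma_{A_i+\Upsilon}$ if $j=i$. Let $Z^{\rm hs}(A;\Upsilon)$ be the partition function of up-right paths from $(1,1)$ to $(N,N)$ that stay in $j\le i$. For a complex measure $\mu$, put
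$$Q_\mu(X,X')=\iint T(x,y)\,e^{-xX-yX'}\mu(dx)\mu(dy).$$

**(A)** (Ref. 16, Section 6.) $Z^{\rm rep}(A)$ and $Z^{\rm hs}(A;0)$ have the same law. The identity is stated there for the symmetric polymer of ref. 20, with diagonal weights $1/(2\gamma_{A_i})$. That normalisation halves both sides.

**(B)** (Ref. 14, Theorem 5.10.) Let $N\ge3$, $v>0$ and $\frac1{2N}<d<\min(\frac12,\Upsilon,A_1,\dots,A_N)$. Then $\mathbb Ee^{-vZ^{\rm hs}(A;\Upsilon)}=\operatorname{Pf}(J-K_{Q_\mu})$, where $\mu=g(x)\,dx/2\pi i$ on $d+i\mathbb R$ and
$$g(x)=\Gamma(2x)\,v^x\rho_\Upsilon(x)\prod_{j=1}^N\rho_{A_j}(x).$$

**(C)** (Ref. 21, Section 5; ref. 22, Theorem 2.3, allows the law to depend on $n$.) For each $n$, let the variables $\omega_{i,x}$ be independent and identically distributed, with mean 0, variance 1 and fourth moment bounded in $n$. Suppose $2\sqrt n\,\beta_n^2\to\sqrt t$. Then the average of $\prod_{i\le n}(1+\beta_n\omega_{i,S_i})$ over a simple random walk $S$ converges in law to $Z(0,t)$.

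**(D)** (A weak form of ref. 23, Theorem 1.2.) $G_t(\sigma)\le Ce^{-c\sigma^2}$ for $\sigma\le0$, uniformly in $t\ge1$.

**(E)** (Ref. 24.) $F(\sigma)=\det(1-B_\sigma)$ on $L^2(0,\infty)$, where $B_\sigma(X,X')=\operatorname{Ai}(X+X'+\sigma)$.

**Bounds on the series.** For $x=\xi+iy$ with $0<\xi<1/2$, put
$$w(x)=\left(\frac{|x\sin2\pi x|}{\xi\sin2\pi\xi}\right)^{1/2}.$$

**Lemma 1.** *For such $x,x_1,\dots,x_k$, and for $\alpha>\xi$,*
$$\Big|\prod_{i<j}\Delta(x_i,x_j)\Big|\le\prod_iw(x_i),\tag{11}$$
$$|\rho_\alpha(x)|\le\rho_\alpha(\xi)\,(1+y^2/\alpha^2)^{-\xi/4}.\tag{12}$$
*Moreover, $|\Gamma(-2x)|\,w(x)$ is bounded in $y$, and is at most $C/\xi$ when $\xi\le1/4$.*

*Proof.* Let $\operatorname{Re}p_i>0$. Cauchy's determinant formula, followed by Gram's inequality for the functions $e^{-p_iu}\in L^2(0,\infty)$, gives
$$\prod_{i<j}\Big|\frac{p_i-p_j}{p_i+p_j}\Big|^2=\Big|\det\frac1{p_i+p_j}\Big|\prod_i|2p_i|\le\prod_i\frac{|p_i|}{\operatorname{Re}p_i}.$$
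Apply this with $p=x$ and with $p=\tan\pi x$. The second choice produces $T$, and has $|p|/\operatorname{Re}p=|\sin2\pi x|/\sin2\pi\xi$. This proves (11).

The product formula for the gamma function gives
$$\frac{|\rho_\alpha(x)|^2}{\rho_\alpha(\xi)^2}=\prod_{u=\alpha,\alpha+1,\dots}\frac{1+y^2/(u+\xi)^2}{1+y^2/(u-\xi)^2}\le\exp\Big(-\sum_u\frac{\xi y^2}{u(u^2+y^2)}\Big).$$
Bounding the sum below by the integral over $(\alpha,\infty)$ proves (12).

Finally, the reflection formula gives $|\Gamma(-2x)|^2w(x)^2=\pi|\rho_1(2x)|/(2\xi\sin2\pi\xi)$. The last claim follows from (12). ∎

By (11), the series (1) is dominated by $\exp\int|f|\,w\,|dx|$. We write $S_d^{\rm even}$ and $S_d^{\rm odd}$ for its terms with even and odd $k$.

**From series to Pfaffians.**

**Lemma 2.** *Suppose that $|f|w$ and $|xy\,f(x)f(y)T(x,y)|$ are integrable along $d+i\mathbb R$, and let $\mu=f\,dx/2\pi i$. Then*
$$\operatorname{Pf}(J-K_{Q_\mu})=S_d^{\rm even}[f].$$
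*If a unit atom at $0$ is added to $\mu$, with $T(0,0)=0$, the Pfaffian equals $S_d[f]$.*

*Proof.* By multilinearity,
$$\operatorname{Pf}[K_{Q_\mu}(X_i,X_j)]_{i,j\le m}=\int\operatorname{Pf}[T(x_a,x_b)]\prod_{i=1}^m x_{2i}\,e^{-(x_{2i-1}+x_{2i})X_i}\,\mu^{\otimes2m}(dx).$$
Integration over the $X_i$ turns the product into $\prod_ix_{2i}/(x_{2i-1}+x_{2i})$. Since $\operatorname{Pf}[T]$ is antisymmetric, we may antisymmetrise this product. The result is
$$(-1)^m\frac{m!}{(2m)!}\operatorname{Pf}\Big[\frac{x_a-x_b}{x_a+x_b}\Big].$$
Now apply Schur's identity $\operatorname{Pf}\big[\frac{p_a-p_b}{p_a+p_b}\big]=\prod_{a<b}\frac{p_a-p_b}{p_a+p_b}$ with $p=x$ and $p=\tan\pi x$. This gives the $k=2m$ term of (1).

With the atom present, terms in which two variables vanish are zero, because $[T]$ then has two equal rows. Terms in which exactly one vanishes give $S_d^{\rm odd}[f]$, because $\Delta(0,x)=1$. ∎

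**Two local identities.** For $b>0$ and $c\in[0,\infty)^m$, define the random vector $z=M_bc$ by
$$z_0=0,\qquad z_i=\frac{c_i+z_{i-1}}{\gamma_{a_i+b}}\quad(1\le i\le m).$$
Each application of $M$ uses fresh gamma variables. The first identity is a form of the known birational exchange of two columns[25]; we include the proof.

**Lemma 3.** *Let $a>b>0$. Put $z=M_bc$, $z'=M_az$, $v=M_ac$ and $v'=M_bv$. Then $(z',z_m)$ has the same law as $(v',\,v_m+\gamma_{a-b}v'_m)$.*

*Proof.* Write $g_iz_i=c_i+z_{i-1}$ and $g_i'z_i'=z_i+z'_{i-1}$, where $g_i$ and $g_i'$ have shapes $a_i+b$ and $a_i+a$. Take an independent $k_0=\gamma_{a-b}$, and define recursively
$$\hat g_i=g_i+k_{i-1},\qquad\hat g_i'=\frac{g_i'g_i}{\hat g_i},\qquad k_i=\frac{g_i'k_{i-1}}{\hat g_i}.$$
The sum and the ratio of two independent gamma variables are independent. Hence $\hat g_i,\hat g_i',k_i$ are independent gamma variables of shapes $a_i+a$, $a_i+b$ and $a-b$. By induction, all the $\hat g_i$ and $\hat g'_i$, together with $k_m$, are independent.

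Set $v_i'=z_i'$ and $v_i=z_i-k_iz_i'$. Using $\hat g_i'=g_i'-k_i$ and $\hat g_ik_i=g_i'k_{i-1}$, we find
$$\hat g_iv_i=c_i+v_{i-1},\qquad\hat g_i'v_i'=v_i+v'_{i-1}.$$
Thus $v=M_ac$, $v'=M_bv$ and $z_m=v_m+k_mv_m'$. ∎

The second identity converts a quadratic boundary term into a linear one. For $y\ge0$ put
$$\varphi_a(y)=\mathbb Ee^{-y^2/(4\gamma_a)}=\frac2{\Gamma(a)}\Big(\frac y2\Big)^aK_a(y),\qquad\psi_a(y)=\mathbb Ee^{-2y/\gamma_{2a}},$$
where $K_a$ is the modified Bessel function. Note that $\varphi_{1/2}(y)=e^{-y}$.

**Lemma 4.** *Let $a>1/2$, let $y,R\ge0$, and put $z=(y+\gamma_{a-1/2}R)/\gamma_{a+1/2}$. Then*
$$\mathbb E\big[e^{-z}\varphi_a(z+R)\big]=e^{-R}\psi_a(y).$$

*Proof.* Let $G=\gamma_{a-1/2}+\gamma_{a+1/2}$ and $B=\gamma_{a+1/2}/G$. These are independent, $G$ has shape $2a$, and $z+R=(y/G+R)/B$.

Put $q(u)=e^{-u}\varphi_a(u)$. The Mellin transform of $e^{-u}K_a(u)$ (ref. 26, 6.621.3) and the duplication formula give, for $\operatorname{Re}p>0$,
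$$\int_0^\infty u^{p-1}q(u)\,du=2^{-p}\,\Gamma(p)\,\frac{\Gamma(p+2a)\,\Gamma(a+\frac12)}{\Gamma(2a)\,\Gamma(p+a+\frac12)}=\frac{2^{-p}\,\Gamma(p)}{\mathbb EB^p}.$$
So $u\mapsto\mathbb E\,q(u/B)$ has Mellin transform $2^{-p}\Gamma(p)$, and therefore equals $e^{-2u}$. The required expectation is $e^R\,\mathbb E\,q(z+R)=e^R\,\mathbb Ee^{-2(y/G+R)}$. ∎

**Proof of Theorem 3.** *The identity in law.* Allow paths to start at any site $(i,n)$, with an extra weight $c_i\ge0$. Let $Y_m(c)$ be the resulting sums, and set
$$U_n(c)=\mathbb E\exp\Big(-2\sum_m\frac{Y_m(c)}{\gamma_{2a_m}}\Big),\qquad V_n(c)=\mathbb E\exp\Big(-\sum_m\frac{Y_m(c)^2}{4\gamma_{a_m}}\Big),$$
with $U_0=V_0=1$. Write $a=a_n$ and $v=M_a(c_1,\dots,c_{n-1})$. Removing the column $l=n$ gives
$$U_n(c)=\mathbb E\big[\psi_a(c_n+v_{n-1})\,U_{n-1}(v)\big],\qquad V_n(c)=\mathbb E\big[\varphi_a(c_n+v_{n-1})\,V_{n-1}(v)\big].\tag{13}$$
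We claim that
$$U_n(c)=\mathbb E\big[e^{-z_n}V_n(z)\big],\qquad z=M_{1/2}\,c.\tag{14}$$

This is trivial for $n=0$. For $n\ge1$, equation (13) turns the right side of (14) into
$$\mathbb E\big[e^{-z_n}\varphi_a(z_n+z'_{n-1})\,V_{n-1}(z')\big],$$
where $z'=M_a(z_1,\dots,z_{n-1})$ and $z_n=(c_n+z_{n-1})/\gamma_{a+1/2}$. By Lemma 3 we may replace $(z',z_{n-1})$ by $(v',\,v_{n-1}+\gamma_{a-1/2}v'_{n-1})$, where $v'=M_{1/2}v$. Lemma 4, with $y=c_n+v_{n-1}$ and $R=v'_{n-1}$, then gives
$$\mathbb E\big[\psi_a(c_n+v_{n-1})\,e^{-v'_{n-1}}V_{n-1}(v')\big].$$
By the induction hypothesis and (13), this is $U_n(c)$.

Since $\varphi_{1/2}(y)=e^{-y}$, the right side of (14) equals $V_{n+1}(c,0)$ with $a_{n+1}=1/2$. Taking $c=(s/2,0,\dots,0)$ yields
$$\mathbb Ee^{-sZ^{\rm flat}(a)}=\mathbb Ee^{-s^2Z^{\rm rep}(a,1/2)/16}.\tag{15}$$
Using $\varphi_{1/2}(y)=e^{-y}$ once more, this is equation (9).

*The exact formula.* Put $N=n+1$, $A=(a_1,\dots,a_n,\frac12)$ and $v=s^2/16$. By (15) and (A), we must evaluate $\mathbb Ee^{-vZ^{\rm hs}(A;0)}$. Ref. 14 also continues (B) to $\Upsilon\le0$; we carry out this step directly in the series form that we need.

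Choose $\frac1{2N}<d_0<\Upsilon<d$. Stirling's formula gives, for $x=\xi+iy$ with $d_0\le\xi\le d$ and large $|y|$,
$$|g(x)|\le Ce^{-\pi|y|}|y|^{-1/2-2N\xi},\qquad|g(x)|\,w(x)\le C|y|^{-2N\xi}.\tag{16}$$
Also $|T(x,x')|\le Ce^{\pi|y-y'|-\pi|y+y'|}$. Since $2Nd_0>1$, Lemma 2 applies on the line $d_0+i\mathbb R$. Hence (B) reads $\mathbb Ee^{-vZ^{\rm hs}}=S_{d_0}^{\rm even}[g]$.

Move the contours to $d+i\mathbb R$, which (11) and (16) permit. The only pole crossed is at $x=\Upsilon$. At most one variable can take this residue, because $\Delta(\Upsilon,\Upsilon)=0$. Therefore
$$\mathbb Ee^{-vZ^{\rm hs}(A;\Upsilon)}=S_d^{\rm even}[g]+v^\Upsilon\prod_{j=1}^N\rho_{A_j}(\Upsilon)\;S_d^{\rm odd}\big[g\,\Delta(\Upsilon,\cdot)\big].\tag{17}$$

Both sides are analytic in $\Upsilon$ in the strip $|\operatorname{Re}\Upsilon|<d$. On the left, $\Upsilon$ enters only through gamma densities of shapes $A_i+\Upsilon$. On the right, (16) holds on $d+i\mathbb R$ locally uniformly in $\Upsilon$, and $\Delta(\Upsilon,\cdot)$ is bounded there.

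Thus (17) holds at $\Upsilon=0$, where its right side reduces to $S_d[g]$. The duplication formula gives
$$\Gamma(2x)\,\rho_0(x)\,\rho_{1/2}(x)=16^x\,\Gamma(-2x).$$
Since $16v=s^2$, this proves (10). ∎

**Proof of Theorem 1.** *The continuum limit.* Take all $a_j$ equal to $\alpha=\sqrt{n/t}$, and let $n\to\infty$. The normalised weights $(2\alpha-1)/\gamma_{2\alpha}$ have mean 1, variance $1/(2\alpha-2)$ and bounded kurtosis. There are $2^{n-1}$ paths, each with $n$ sites, and the weight of the first site tends to 1. By (C), $2(\alpha-\frac12)^nZ^{\rm flat}$ converges in law to $Z(0,t)$.

Set $s=e^{t/24-r}(\alpha-\frac12)^n$ in (10). The left side tends to $\mathbb E\exp(-e^{H-r})$. For fixed $x$, Stirling's formula gives
$$\log\big[(\alpha-\tfrac12)^{2x}\rho_\alpha(x)\big]=\alpha^{-2}\Big(\frac{x^3}3-\frac x{12}\Big)+O(\alpha^{-3}).$$
So the function inside $S_d$ tends to $f$.

For $dn\ge4$, inequality (12) and Bernoulli's inequality give
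$$\big|(\alpha-\tfrac12)^{2x}\rho_\alpha(x)\big|^n\le C\,(1+dty^2/4)^{-1}\qquad(x=d+iy).$$
By Lemma 1, dominated convergence applies to the whole series. This proves the first equality in (2). The second is Lemma 2 with the atom, since $T(x,0)=1=-T(0,x)$.

*Inversion.* Let $W=e^H$ and $L(u)=S_d[\Gamma(-2x)e^{tx^3/3}u^{2x}]$. For $|\arg u|\le\pi$, Lemma 1 and the Gaussian decay of $e^{tx^3/3}$ show that this series is dominated by $\exp(C|u|^{2d})$. It is analytic in the cut plane, and so equals $\mathbb Ee^{-uW}$ for $\operatorname{Re}u\ge0$.

For $\ell>0$,
$$\mathbb E(\ell-W)_+=\frac1{2\pi i}\int_{1+i\mathbb R}e^{u\ell}L(u)\,\frac{du}{u^2}.$$
The function $e^{u\ell}L(u)$ is bounded on the imaginary axis. It is also bounded on both sides of the negative axis, because $2d<1$. By the Phragmén–Lindelöf principle it is bounded in both left quadrants.

We may therefore deform the line to a Hankel contour $\mathcal H$ around the negative axis. Differentiating in $\ell$ then gives
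$$\operatorname{Prob}(W\le\ell)=\frac1{2\pi i}\int_{\mathcal H}e^{u\ell}L(u)\,\frac{du}u .$$
The domination above allows termwise integration, using
$$\frac1{2\pi i}\int_{\mathcal H}e^{u\ell}u^{2p-1}\,du=\frac{\ell^{-2p}}{\Gamma(1-2p)}.\tag{18}$$
With $\ell=e^r$ we obtain (3), together with its absolute convergence. ∎

**Proof of Theorem 2.** *Rescaling.* Put $\varepsilon=t^{-1/3}\le1/20$. In (3) substitute $r=\sigma/(2\varepsilon)$ and $x_i=\varepsilon z_i$, where $z_i=\delta+iy_i$ and $0<\delta\le1$. Then
$$G_t(\sigma)=\sum_k\frac1{k!}\int I_k(z)\,\Phi(\varepsilon z)\prod_i\frac{dz_i}{2\pi i},$$
where, with $\operatorname{sinc}x=\sin(\pi x)/(\pi x)$,
$$I_k(z)=(-1)^k\prod_i\frac{e^{z_i^3/3-\sigma z_i}}{2z_i}\prod_{i<j}\Big(\frac{z_i-z_j}{z_i+z_j}\Big)^2,\qquad\Phi(x)=\frac{\prod_i\Gamma(1-2x_i)}{\Gamma(1-2\sum_ix_i)}\prod_{i<j}\frac{\operatorname{sinc}(x_i-x_j)}{\operatorname{sinc}(x_i+x_j)}.$$

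Let $p_m=\sum_ix_i^m$ and $\|x\|=\sum_i|x_i|$. We use the Taylor series
$$\log\Gamma(1-2x)=-2\Gamma'(1)x+\sum_{m\ge2}\frac{\zeta(m)}m(2x)^m,\qquad\log\operatorname{sinc}x=-\sum_{m\text{ even}}\frac{2\zeta(m)}mx^m,$$
and, for even $m$, the identity
$$\sum_{i<j}\big[(x_i+x_j)^m-(x_i-x_j)^m\big]=\sum_{l\text{ odd}}\binom mlp_lp_{m-l}-2^{m-1}p_m .$$
Together they give
$$\log\Phi=\sum_{m\ge3\text{ odd}}\frac{2^m\zeta(m)}m\,(p_m-p_1^m)+\sum_{m\ge2\text{ even}}\frac{\zeta(m)}m\Big[2\sum_{l\text{ odd}}\binom mlp_lp_{m-l}-2^mp_1^m\Big].\tag{19}$$
In particular, $|\Phi|\le C$ for $\|x\|\le1/4$, uniformly in $k$.

The $m=2$ term of (19) vanishes. Writing $\Phi=\sum_jP_j$ with $P_j$ homogeneous of degree $j$, we obtain
$$P_0=1,\qquad P_1=P_2=0,\qquad P_3=\tfrac83\zeta(3)(p_3-p_1^3),\qquad P_4=4\zeta(4)\,p_1(p_3-p_1^3).$$
Define
$$F_j(\sigma)=\sum_k\frac1{k!}\int I_k(z)P_j(z)\prod_i\frac{dz_i}{2\pi i}.$$
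By Cauchy's theorem this does not depend on $\delta$. Put $R_N=G_t-\sum_{j<N}\varepsilon^jF_j$.

*The remainder.* Cauchy's estimates give $|P_j(z)|\le C(4\|z\|)^j$. Treating the cases $\varepsilon\|z\|\le1/8$ and $\varepsilon\|z\|>1/8$ separately, we get
$$\Big|\Phi(\varepsilon z)-\sum_{j<N}\varepsilon^jP_j(z)\Big|\le C_N(\varepsilon\|z\|)^N\big(1+|\Phi(\varepsilon z)|\big).$$

Equation (18) with $\ell=1$ shows that
$$|1/\Gamma(1-2p)|\le Ce^{2\pi|\operatorname{Im}p|}\,\Gamma(1+2\operatorname{Re}p)\qquad(\operatorname{Re}p\ge0).$$
For $p=\varepsilon\sum_iz_i$ we have $2\operatorname{Re}p\le k/10$. Log-convexity then gives $\Gamma(1+2\operatorname{Re}p)\le(k!)^{1/10}$. Lemma 1, together with the Gram bound in its proof, yields
$$|I_k(z)|\big(1+|\Phi(\varepsilon z)|\big)\le C\,(k!)^{1/10}\prod_i\frac C\delta\,e^{-\sigma\delta-\delta y_i^2+2\pi\varepsilon|y_i|}.$$

Now use $\|z\|^N\le N!\,\delta^{-N}e^{\delta\|z\|}$ and integrate. For $\varepsilon\le\delta$ we obtain
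$$|R_N|\le C_N\Big(\frac\varepsilon\delta\Big)^N\sum_{k\ge1}\frac{\Lambda^k}{(k!)^{9/10}},\qquad\Lambda=C\delta^{-3/2}e^{-\sigma\delta}.$$
The sum is at most $C\Lambda\exp(C\Lambda^{10/9})$.

For $\sigma\ge-1$, the choice $\delta=1$ proves (4). For $-1/\varepsilon\le\sigma\le-1$, the choice $\delta=1/|\sigma|$ gives
$$|R_N(\sigma)|\le C_N\,\varepsilon^N\exp(C|\sigma|^{5/3}).\tag{20}$$

*The lower tail.* Fix $j$, let $-\sigma$ be large, and put $\varepsilon_0=e^{-c\sigma^2/(j+1)}$ with $c$ as in (D). By (D) and (20), for $0<\varepsilon\le\varepsilon_0$ the polynomial $\sum_{i\le j}\varepsilon^iF_i(\sigma)$ is bounded by $C_j\varepsilon_0^{j+1}\exp(C|\sigma|^{5/3})$. Its leading coefficient is at most $C_j\varepsilon_0^{-j}$ times this bound. Hence
$$|F_j(\sigma)|\le C_je^{-c_j\sigma^2}\qquad(\sigma\le-1).\tag{21}$$

There are now two cases for $\sigma\le-1$. If $\varepsilon\le\exp(-|\sigma|^{7/4})$, write $R_N=\varepsilon^NF_N+R_{N+1}$ and apply (20) and (21). Otherwise, (D) and (21) give
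$$|R_N|\le C_Ne^{-c_N\sigma^2}\le C_N\,\varepsilon^N\exp\big(N|\sigma|^{7/4}-c_N\sigma^2\big).$$
In both cases (4) follows.

*The coefficients.* Cauchy's determinant formula gives $I_k=(-1)^k\det[1/(z_i+z_j)]\prod_ie^{z_i^3/3-\sigma z_i}$. The contour integral for $\operatorname{Ai}$ then identifies $F_0$ with the determinant in (E), so $F_0=F$.

Inserting a factor $p_1$ into the series acts as $-\partial_\sigma$. Replacing $z_i^3/3$ by $\tau z_i^3/3$ turns the series into $F(\sigma\tau^{-1/3})$, by scaling. Differentiating at $\tau=1$ shows that inserting $p_3$ produces $-\sigma F'$. The bounds above justify these termwise derivatives, and (5) follows.

*The cumulants.* The weight $e^{-|\sigma|}$ in (4) allows integration against any polynomial, so all moments and cumulants have complete expansions. Let $\mathcal K(\theta)=\sum_m\kappa_m\theta^m/m!$. Integrating (5) by parts shows that the cumulant generating series of $2\varepsilon H$ is, coefficient by coefficient,
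$$\mathcal K(\theta)+\Big(\tfrac83\zeta(3)\,\varepsilon^3+4\zeta(4)\,\varepsilon^4\theta\Big)\big(\theta\mathcal K'(\theta)-\theta^3\big)+O(\varepsilon^5).$$
The coefficients of $\theta$ and $\theta^2$ give (6) and (7). The same series gives (8). ∎

---

1. Kardar, M., Parisi, G. & Zhang, Y.-C. Dynamic scaling of growing interfaces. *Phys. Rev. Lett.* **56**, 889–892 (1986).
2. Takeuchi, K. A., Sano, M., Sasamoto, T. & Spohn, H. Growing interfaces uncover universal fluctuations behind scale invariance. *Sci. Rep.* **1**, 34 (2011).
3. Takeuchi, K. A. & Sano, M. Evidence for geometry-dependent universal fluctuations of the Kardar-Parisi-Zhang interfaces in liquid-crystal turbulence. *J. Stat. Phys.* **147**, 853–890 (2012).
4. Sasamoto, T. & Spohn, H. One-dimensional Kardar-Parisi-Zhang equation: an exact solution and its universality. *Phys. Rev. Lett.* **104**, 230602 (2010).
5. Amir, G., Corwin, I. & Quastel, J. Probability distribution of the free energy of the continuum directed random polymer in 1+1 dimensions. *Commun. Pure Appl. Math.* **64**, 466–537 (2011).
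6. Calabrese, P. & Le Doussal, P. Exact solution for the Kardar-Parisi-Zhang equation with flat initial conditions. *Phys. Rev. Lett.* **106**, 250603 (2011).
7. Le Doussal, P. & Calabrese, P. The KPZ equation with flat initial condition and the directed polymer with one free end. *J. Stat. Mech.* P06001 (2012).
8. Ortmann, J., Quastel, J. & Remenik, D. A Pfaffian representation for flat ASEP. *Commun. Pure Appl. Math.* **70**, 3–89 (2017).
9. Bisi, E. & Zygouras, N. Point-to-line polymers and orthogonal Whittaker functions. *Trans. Amer. Math. Soc.* **371**, 8339–8379 (2019).
10. Quastel, J. & Sarkar, S. Convergence of exclusion processes and the KPZ equation to the KPZ fixed point. *J. Amer. Math. Soc.* **36**, 251–289 (2023).
11. Virág, B. The heat and the landscape I. arXiv:2008.07241 (2020).
12. Wu, X. The KPZ equation and the directed landscape. arXiv:2305.00547 (2023).
13. Ferrari, P. L. & Frings, R. Finite time corrections in KPZ growth models. *J. Stat. Phys.* **144**, 1123–1150 (2011).
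14. Imamura, T., Mucciconi, M. & Sasamoto, T. Solvable models in the KPZ class: approach through periodic and free boundary Schur measures. arXiv:2204.08420 (2022).
15. Seppäläinen, T. Scaling for a one-dimensional directed polymer with boundary conditions. *Ann. Probab.* **40**, 19–73 (2012).
16. Bisi, E., O'Connell, N. & Zygouras, N. The geometric Burge correspondence and the partition function of polymer replicas. *Selecta Math.* **27**, 100 (2021).
17. Krajenbrink, A. & Le Doussal, P. Replica Bethe Ansatz solution to the Kardar-Parisi-Zhang equation on the half-line. *SciPost Phys.* **8**, 035 (2020).
18. Baik, J. & Rains, E. M. Algebraic aspects of increasing subsequences. *Duke Math. J.* **109**, 1–65 (2001).
19. Barraquand, G. & Wang, S. An identity in distribution between full-space and half-space log-gamma polymers. arXiv:2108.08737 (2021).
20. O'Connell, N., Seppäläinen, T. & Zygouras, N. Geometric RSK correspondence, Whittaker functions and symmetrized random polymers. *Invent. Math.* **197**, 361–416 (2014).
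21. Alberts, T., Khanin, K. & Quastel, J. The intermediate disorder regime for directed polymers in dimension 1+1. *Ann. Probab.* **42**, 1212–1256 (2014).
22. Caravenna, F., Sun, R. & Zygouras, N. Polynomial chaos and scaling limits of disordered systems. *J. Eur. Math. Soc.* **19**, 1–65 (2017).
23. Corwin, I. & Ghosal, P. KPZ equation tails for general initial data. *Electron. J. Probab.* **25**, 66 (2020).
24. Ferrari, P. L. & Spohn, H. A determinantal formula for the GOE Tracy-Widom distribution. *J. Phys. A* **38**, L557–L561 (2005).
25. Noumi, M. & Yamada, Y. Tropical Robinson-Schensted-Knuth correspondence and birational Weyl group actions. *Adv. Stud. Pure Math.* **40**, 371–442 (2004).
26. Gradshteyn, I. S. & Ryzhik, I. M. *Table of Integrals, Series, and Products*, 7th ed (Academic Press, Amsterdam, 2007).
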